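\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\F{\mathbb{F}}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\P{\mathcal{P}}
\def\I{\mathcal{I}}
\def\Cf{\mathcal{C}}
\def\En{\mathsf{H}}
\def\MI{\mathsf{I}}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}

\title{On a Szemer\'edi--Trotter theorem for hyperplanes\\ over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it\small
We prove an incidence theorem for points and hyperplanes which holds in every dimension, over every field and for all configurations. As a consequence, for any $A\subseteq\F_p$ we obtain asymptotic formulae for the number of $k$--tuples of $A^d$ lying in a hyperplane and for the number of singular matrices with entries in $A$. The error terms are best possible up to logarithms, and the same formulae hold for all distributions that do not concentrate on flats.}

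\section{Introduction}

Let $\F$ be a field of characteristic $p$, where we put $p=\infty$ if the characteristic is zero. Let $\P$ be a set of $N$ points and $\Pi$ a set of $M$ hyperplanes in the projective space $\PP^d(\F)$. We study the number of incidences
\[
\I(\P,\Pi):=|\{(q,V)\in\P\times\Pi ~:~ q\in V\}|
\]
and the number $\Cf_k(\P)$ of ordered $k$--tuples of points of $\P$ which lie in a common hyperplane.

For $d=2$ the orders of magnitude are now known. The Szemer\'edi--Trotter theorem \cite{ST} implies $\Cf_3(A^2)\ll|A|^4\log|A|$ for $A\subset\R$. For $A\subseteq\F_p$ the formula $\Cf_4(A^2)=|A|^8/p^2+O(|A|^5\log|A|)$ was proved in \cite{MPRRS}. Shkredov \cite{Sh} obtained power savings for quintuples when $A$ has small energies, and he pointed to the sharp formula for $\Cf_3(A^2)$ as an important open problem. The missing ingredient was the Szemer\'edi--Trotter theorem in characteristic $p$. It was recently proved by Lewko \cite{Lewko}, and a similar estimate was found independently by Miao and Xie \cite{MX}.

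For $d\ge3$ all points may lie on a line contained in all hyperplanes, so any bound has to take the intermediate flats into account. Over $\R$ this was done by Elekes and T\'oth \cite{ET}, Apfelbaum and Sharir \cite{AS} and Do \cite{Do}, whose arguments rest on partitions of the space. In positive characteristic we have Rudnev's theorem \cite{Rudnev} for $d=3$ and the combinatorial bounds of Milojevi\'c, Sudakov and Tomon \cite{MST} for all $d$. The latter are sharp for suitable finite fields, but they do not improve when the configuration is small compared with $p$.

Our main result requires no assumptions on the configuration. Let $P_a$ be the maximal number of points of $\P$ on an $a$--dimensional flat, and let $Q_b$ be the maximal number of hyperplanes of $\Pi$ containing a $b$--dimensional flat. Thus $P_0=Q_{d-1}=1$. In incidence bounds the sign $\lesssim$ hides a power of $\log(4NM)$ with exponent depending only on $d$.

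\begin{theorem}\label{t:main}
Let $d\ge2$ and let $\F$ be any field. Then $\I(\P,\Pi)\lesssim NM/p+\mathcal E$, where
\begin{equation}\label{f:main}
\mathcal E=\sum_{0\le a<b\le d-1}(NM)^{1-\frac1{b-a+2}}\,(P_aQ_b)^{\frac1{b-a+2}}+\sum_{a=0}^{d-1}\min\{MP_a,\,NQ_a\}\,.
\end{equation}
If $\F=\F_p$, then $|\I(\P,\Pi)-NM/p|\lesssim\mathcal E$.
\end{theorem}

For $d=2$ we have $\mathcal E\le(NM)^{2/3}+N+M$. The more precise Theorem \ref{t:structure} below also contains Rudnev's bound, up to logarithms.

Following \cite{ET}, call a hyperplane $V$ {\it non--degenerate} if no $(d-2)$--dimensional flat contains more than $99\%$ of the points of $V\cap\P$. Dually, call a point {\it non--degenerate} if no line lies in more than $99\%$ of the hyperplanes of $\Pi$ through it.

\begin{corollary}\label{c:nondeg}
The number of incidences between non--degenerate points of $\P$ and non--degenerate hyperplanes of $\Pi$ is $\lesssim NM/p+(NM)^{d/(d+1)}$. The exponent $d/(d+1)$ is best possible for every $d\ge 2$.
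\end{corollary}

We turn to asymptotic formulae. For $k>d$ put
\[
\theta_{k,d}=1-\prod_{i=k-d}^{k}(1-p^{-i})=p^{d-k}(1+O(1/p))\,.
\]
This is the probability that $k$ uniformly random vectors do not span $\F_p^{d+1}$.

\begin{theorem}\label{t:tuples}
Let $k>d\ge1$ and $\delta\in(0,1]$. Let $\xi_1,\dots,\xi_k$ be independent random points of $\PP^d(\F)$, each taking finitely many values, such that
\begin{equation}\label{f:Frostman}
\Pr(\xi_i\in V)\le\delta^{\,\codim V}\qquad\mbox{for all flats $V$ and all $i$}\,.
\end{equation}
Let $\Lambda$ be the probability that $\xi_1,\dots,\xi_k$ lie in a hyperplane. Then $\Lambda\lesssim1/p+\delta^{k-1}$, and for $\F=\F_p$ one has
\begin{equation}\label{f:tuples}
|\Lambda-\theta_{k,d}|\lesssim\delta^{k-1}\,.
\end{equation}
Here $\lesssim$ hides a power of $\log(4/\delta)$ with exponent depending only on $k$.
\end{theorem}

The coordinates of the points $\xi_i$ need not be independent. Cartesian products are a special case.

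\begin{corollary}\label{c:product}
Let $A\subseteq\F_p$, $|A|\ge2$, and $k>d\ge1$. Then
\begin{equation}\label{f:product}
\Cf_k(A^d)=\theta_{k,d}\,|A|^{dk}+O\big(|A|^{dk-k+1}\log^{O(1)}|A|\big)\,.
\end{equation}
For $m\ge2$ the number of singular $m\times m$ matrices with entries in $A$ is
\begin{equation}\label{f:singular}
\Big(1-\prod_{i=1}^m(1-p^{-i})\Big)|A|^{m^2}+O\big(|A|^{m^2-m+1}\log^{O(1)}|A|\big)\,.
\end{equation}
The implied constants depend only on $k$ and on $m$, respectively.
\end{corollary}

The hyperplanes $x_1=a$, $a\in A$, already contain $|A|^{dk-k+1}$ tuples. If $A$ is a geometric progression, then $\gg|A|^{m^2-m+1}$ matrices have two proportional rows. Hence neither exponent can be lowered. We also show that for $k=d+1$ the error in \eqref{f:product} is $\gg|A|^{d^2}$ for {\it every} set $A$ with $|A|\le cp$, where $c=c(d)>0$.

The case $d=2$, $k=3$ of \eqref{f:product} is the question from \cite{Sh}, and for it the planar theorem suffices. As far as we know, \eqref{f:product} is new for all $d\ge3$. The asymptotic formulae of Vinh \cite{Vinh_det} for determinants need $|A|>\sqrt p$, whereas \eqref{f:singular} is asymptotic once $|A|>p^{1/(m-1)+\varepsilon}$. See \cite{Arutyunyan}, \cite{SS} for other results on matrices with entries in arbitrary sets, and \cite{Maples} for the different regime $m\to\infty$.

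The planar theorem is our only incidence tool, and we use it as a black box. The main step is the entropy inequality of Proposition \ref{p:main} for a random pair of nested subspaces. The language in which we state it is an elementary version of Hrushovski's pseudofinite dimensions, see \cite{Hrushovski}, \cite{BB}, and conditionally independent copies are used as in \cite{ZY}. Passing to the hyperplanes through several random points is also a feature of \cite{MST}. In the discretized Euclidean setting, hyperplane estimates were derived from planar ones, by induction on the dimension, by Cs\"ornyei and Stull \cite{CS}. We do not compute the powers of the logarithms.

In section \ref{sec:applications} we extend the Elekes--T\'oth theorem to all fields, find large complete bipartite subgraphs in incidence graphs and study the distribution of determinants.

\section{Definitions and preliminaries}

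Constants in the signs $\ll$, $\gg$, $O$ may depend on $d$ and $k$, and $\log$ is the binary logarithm. We put $m=d+1$ and identify flats with linear subspaces of $\F^m$. The symbol $\dim$ refers to the linear dimension. If $f$ is a function or a measure on $\PP^d(\F)$, then $f(V)=\sum_{q\in V}f(q)$.

We use \cite[Theorem 1]{Lewko} in the following form.

\begin{theorem}\label{t:Lewko}
Any $N$ points and $M$ lines in $\F^2$ have at most $3(NM)^{2/3}+N+M+2NM/p$ incidences.
\end{theorem}

The same bound holds for the number of inclusions between $N$ subspaces of dimension $w$ and $M$ subspaces of dimension $w+1$, where $1\le w\le m-2$. Indeed, pass to an infinite extension of $\F$, intersect everything with a generic subspace of codimension $w-1$, and apply a generic linear map onto a three--dimensional space. We get $N$ distinct points and $M$ distinct lines of a projective plane, and all inclusions survive. It remains to choose a generic affine chart.

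In $\PP^d(\F_p)$ the number of hyperplanes through one point exceeds the number through two distinct points by $p^{d-1}$. This gives the standard identity
\begin{equation}\label{f:variance}
\sum_{\codim V=1}f(V)^2=p^{d-1}\|f\|_2^2\qquad\mbox{whenever}\quad\sum_qf(q)=0\,.
\end{equation}

\bigskip

{\bf Sequences.} We prove our bounds by contradiction, starting from a sequence of counterexamples. Thus the field, the random variables and a parameter $L\ge2$ depend on a hidden index, while $d$ and $k$ are fixed. In this setting $O(1)$ means bounded along the sequence. We write
\[
f\preceq g\quad\mbox{if}\quad f\le g+O(\log L)\,,\qquad\qquad f\prec g\quad\mbox{if}\quad(g-f)/\log L\to\infty\,,
\]
and $f\approx g$ if $f\preceq g\preceq f$. An event $E$ is {\it substantial} if $\log\Pr(E)\approx0$ and {\it negligible} if $\log\Pr(E)\prec0$. Along a subsequence we always have $f\prec g$ or $g\preceq f$, and we pass to subsequences without further mention.

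\bigskip

{\bf Flat variables.} Every argument below involves $O(1)$ random variables, each taking at most $2^{O(L)}$ values. By $\En$ and $\MI$ we denote the Shannon entropy and the mutual information. A variable $X$ is {\it flat} if $|\supp X|\cdot\max_x\Pr(X=x)\le L^{O(1)}$. In this case
\begin{equation}\label{f:flat}
\En(X)\approx\log|\supp X|\approx-\log\max_x\Pr(X=x)\,.
\end{equation}
Conditioning on a substantial event does not enlarge supports and multiplies probabilities by at most $L^{O(1)}$. Hence a flat variable stays flat, and its entropy changes by $O(\log L)$.

Any variable $X$ becomes flat after conditioning on a suitable substantial event. Indeed, the values of probability less than $1/(2|\supp X|)$ have total mass at most $1/2$, and the others fall into $O(L)$ dyadic classes. We therefore adopt the following convention.

\begin{quote}
{\it Whenever a variable is introduced, we condition on a substantial event so that all tuples of our variables are flat and all random subspaces have constant dimension. Negligible events are discarded.}
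\end{quote}

After this, all conditional entropies and mutual informations are stable up to $\approx$ under any later conditioning on substantial events. Inclusions and non--inclusions of random subspaces are understood to hold with probability one.

We call $X_1,\dots,X_j$ {\it independent over} $T$ if $\En(X_1,\dots,X_j|T)\approx\sum_l\En(X_l|T)$. If $X$ and $\Theta$ are independent over $T$, then the chain rule gives, for any variable $S$,
\begin{equation}\label{f:indep}
\MI(X;S|T)\preceq\MI(X;S|\Theta,T)\qquad\mbox{and}\qquad\MI(X;T|\Theta)\preceq\MI(X;T)\,.
\end{equation}
The same holds with an extra variable added to all the conditions.

A {\it copy of $X$ over $T$} is a new variable $X'$ drawn from the conditional law of $X$ given $T$, conditionally independently of the tuple $\Omega$ of all earlier variables. After flattening, $(X',T)$ has the same entropies as $(X,T)$ up to $\approx$. Moreover, $X'$ and $\Omega$ remain independent over $T$. The reason is that $\MI(X';\Omega|T)$ is at most the Kullback--Leibler divergence of the new joint law from the old, conditionally independent one, and this divergence is $O(\log L)$.

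\bigskip

{\bf Spans and cores.} Let $X\subseteq U$ be random subspaces of $\F^m$ and let $T$ be a variable.
\begin{itemize}
\item We write $U=\Span(X|T)$ if $U$ is a function of $T$ and, for each subspace $Y$ which is a function of $T$, the event $\{X\subseteq Y,\ U\not\subseteq Y\}$ is negligible.
\item We write $X=\core(U|T)$ if $X$ is a function of $T$ and, for each subspace $Y$ which is a function of $T$, the event $\{Y\subseteq U,\ Y\not\subseteq X\}$ is negligible.
\end{itemize}
So the span is the least subspace containing $X$ that $T$ determines, and the core is the largest subspace of $U$ that $T$ determines. Passing to annihilators interchanges the two notions, and we call this {\it duality}. Both relations survive conditioning on substantial events and are inherited by copies. They also survive the replacement of $T$ by a function of $T$ which still determines the span (the core).

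Spans exist after conditioning. Indeed, take the least $u$ for which, along a subsequence, some $u$--dimensional function $U$ of $T$ contains $X$ with substantial probability, and condition on this event. The required property follows from minimality, applied to $Y\cap U$. By duality, cores exist as well.

We say that a pair $X\subseteq U$ is {\it closed over} $T$ if
\[
U=\Span(X|U,T)\qquad\mbox{and}\qquad X=\core(U|X,T)\,.
\]
Every pair $X\subseteq V$ has a {\it closure} over $T$. This is a closed pair $W\subseteq U$ such that $X\subseteq W\subseteq U\subseteq V$, the subspace $W$ is a function of $(X,T)$, and $U$ is a function of $(V,T)$. To obtain it, replace $V$ by $\Span(X|V,T)$ or $X$ by $\core(V|X,T)$ as long as this decreases $\dim V-\dim X$. Clearly, $\MI(W;U|T)\le\MI(X;V|T)$.

\begin{lemma}\label{l:generic}
Let $U=\Span(X|T)$, and let $X$ and $\Theta$ be independent over $T$. Then $U=\Span(X|T,\Theta)$. In particular, a proper subspace of $U$ determined by $(T,\Theta)$ does not contain $X$.
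\end{lemma}

\begin{proof}
Suppose that $E=\{X\subseteq Y,\ U\not\subseteq Y\}$ is substantial for some function $Y$ of $(T,\Theta)$, and condition on $E$. We still have $\MI(X;\Theta|T)\approx0$. This quantity is the divergence of the law of $(X,\Theta,T)$ from the coupling in which $X$ and $\Theta$ are exactly independent given $T$. By Jensen's inequality, $E$ has probability at least $2^{-\MI(X;\Theta|T)}$ in that coupling. Choosing the best value of $\Theta$ for each value of $T$, we get a function of $T$ which contradicts $U=\Span(X|T)$.
\end{proof}

The next lemma is the entropy form of the trivial count of rich flats by the tuples spanning them.

\begin{lemma}\label{l:trivial}
$1)$ Let $X_1,\dots,X_j\subseteq S$, where $S=\sum_l\Span(X_l|S,T)$ and $\MI(X_l;S|T)\preceq\lambda$ for all $l$. Then for any random subspace $Y\subseteq S$ one has
\begin{equation}\label{f:trivial_1}
\En(S|Y,T)\preceq(\dim S-\dim Y)\lambda\,.
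\end{equation}
$2)$ Let $X=\core(U|X,T)$ and $\MI(X;U|T)\preceq\lambda$. Then for any random subspace $Y\supseteq X$ one has
\begin{equation}\label{f:trivial_2}
\En(X|Y,T)\preceq(\dim Y-\dim X)\lambda\,.
\end{equation}
\end{lemma}

\begin{proof}
We prove \eqref{f:trivial_1} by downward induction on $\dim Y$. The case $Y=S$ is clear. If $Y\ne S$, then after conditioning there is $l$ with $\Span(X_l|S,T)\not\subseteq Y$. Let $X'$ be a copy of $X_l$ over $(S,T)$. Lemma \ref{l:generic} gives $X'\not\subseteq Y$, and by \eqref{f:indep}
\[
\En(S|Y,T)=\MI(X';S|Y,T)+\En(S|X',Y,T)\preceq\lambda+\En(S|Y+X',T)\,.
\]
This completes the induction. The second statement is dual to the case $j=1$ of the first.
\end{proof}

\section{The proof of the main result}

We begin by rewriting the planar theorem in terms of entropy.

\begin{lemma}\label{l:plane}
Let $X\subset U$ and $\dim U=\dim X+1$. Put $x=\En(X|U,T)$, $y=\En(U|X,T)$ and $\kappa=\MI(X;U|T)$. If $x\succ0$, $y\succ0$ and $\kappa\prec\log p$, then $x+y\preceq\kappa$.
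\end{lemma}

\begin{proof}
Let $a_t$, $b_t$, $e_t$ be the numbers of values of $X$, of $U$ and of $(X,U)$ on the event $T=t$. Then
\[
\mathbb E\,a_T\le|\supp(X,T)|\cdot\max_t\Pr(T=t)\,,\qquad\mathbb E\,e_T^{-1}\le|\supp T|\cdot\max_z\Pr((X,U,T)=z)\,,
\]
and $b_T$ is treated as $a_T$. By \eqref{f:flat} and Markov's inequality there is $t$ with
\[
\log a_t\preceq x+\kappa\,,\qquad\log b_t\preceq y+\kappa\,,\qquad\log e_t\succeq x+y+\kappa\,.
\]
Theorem \ref{t:Lewko} and the remark after it give
\[
x+y+\kappa\preceq\max\Big\{\tfrac23(x+y+2\kappa),\ x+\kappa,\ y+\kappa,\ x+y+2\kappa-\log p\Big\}\,.
\]
Our assumptions exclude the last three terms, and the first gives the result.
\end{proof}

The next lemma is a version of Beck's theorem \cite{Beck} that the line through two random points is usually poor. In positive characteristic this fails for large sets, which is why we need condition \eqref{f:Beck_cond}.

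\begin{lemma}\label{l:Beck}
Let $R_0,R_1$ be $r$--dimensional subspaces, independent over $B$, with $\Span(R_0|B)=\Span(R_1|B)=U$. Suppose that $G=R_0+R_1$ has dimension $r+1$, that $e:=\dim U-\dim G\ge1$, and that
\begin{equation}\label{f:Beck_cond}
\En(G|R_1,B)\preceq e\lambda\,,\qquad\mbox{where}\quad\lambda\prec\log p\,.
\end{equation}
Then $\min\{\En(R_0|G,R_1,B),\,\En(R_1|G,R_0,B)\}\approx0$.
\end{lemma}

\begin{proof}
Everything is taken over $B$, which we omit. Suppose that $\En(R_0|G,R_1)\succ0$ and $\En(R_1|G,R_0)\succ0$. We shall find a subspace $F\supset G$ inside which Lemma \ref{l:plane} applies.

Let $R_2,\dots,R_{e+1}$ be successive copies of $R_1$ over $R_0$. Then $R_0,\dots,R_{e+1}$ are independent and $\dim(R_0+R_i)=r+1$ for $i\ge1$. Put $F_i=R_0+\dots+R_i$. By Lemma \ref{l:generic} we have $R_i\not\subseteq F_{i-1}$, so $\dim F_i=r+i$ and $F_{e+1}=U$. Also, $G=F_{i-1}\cap(G+R_i)$ for $i\ge2$. Given $\mathcal R=(R_1,\dots,R_{e+1})$, the subspace $F_i$ is a function of $F_{i-1}$, and it is a function of $G+R_i$ as well. Hence
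\[
e\lambda\succeq\En(G|\mathcal R)=\sum_{i=2}^{e+1}\En(F_{i-1}|F_i,\mathcal R)\ge\sum_{i=2}^{e+1}\En(G|G+R_i,\mathcal R)\,.
\]
Choose $i$ giving the least term of the last sum, and put
\[
R=R_i\,,\qquad F=G+R\,,\qquad G'=R_0+R\,,\qquad E=(F,R)\,.
\]
The remaining copies are independent of $(R_0,R_1,R)$, so
\begin{equation}\label{f:B1}
\En(G|R_1,E)\preceq\lambda\,.
\end{equation}
Since $R$ is independent of $(R_0,R_1)$ and $F$ is a function of $(G,R)$, we have
\begin{equation}\label{f:B2}
\En(R_0|G,E)\succ0\,,\qquad\En(R_1|G,E)\succ0\,.
\end{equation}
Further, $R_0=G\cap G'$ and $F=G'+R_1$. As $R$ is a copy of $R_1$ over $R_0$, it follows that
\begin{equation}\label{f:B3}
\En(G'|E)\ge\En(R_0|G,E)\succ0\,,\qquad\En(G|E)\ge\En(R_0|G',R,R_1)\approx\En(R_0|G,R_1)\succ0\,.
\end{equation}

We claim that $R_0$ and $R_1$ are independent over $E$. Let $R_0^*$ be a copy of $R_0$ over $E$. Then $R_0^*+R$ has codimension one in $F$. Suppose that it contains $R_1$ with substantial probability, and condition on this. Since $R_1\ne R$, we get $R_0^*+R=R_1+R$. Thus $\En(G'|E)\approx\En(R_0^*+R|R_1,E)=0$, contrary to \eqref{f:B3}. So we may assume that $F=R_0^*+R_1+R$, and then
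\begin{align*}
\En(R_0|E)+\En(R_1,F|R)&\approx\En(R_0^*,R_1,F|R)=\En(R_0^*,R_1|R)\preceq\En(R_0)+\En(R_1)\\
&\approx\En(R_0,R_1|R)=\En(R_0|R_1,E)+\En(R_1,F|R)\,.
\end{align*}
This proves the claim.

For $l=0,1$ put $\kappa_l=\MI(R_l;G|E)$ and $y_l=\En(G|R_l,E)$. The claim, \eqref{f:indep} and \eqref{f:B1} give $\kappa_0\preceq y_1\preceq\lambda$ and $\kappa_1\preceq y_0$. Choose $l$ for which $\kappa_l$ is minimal. Then $\kappa_l\prec\log p$ and $\kappa_l\preceq y_l$. Moreover, $\kappa_l+y_l=\En(G|E)\succ0$, so $y_l\succ0$. By \eqref{f:B2} we can apply Lemma \ref{l:plane} to the pair $R_l\subset G$ over $E$, and we obtain
\[
\En(R_l|G,E)+y_l\preceq\kappa_l\preceq y_l\,.
\]
This contradicts \eqref{f:B2}.
\end{proof}

We can now prove the main inequality.

\begin{proposition}\label{p:main}
Let $X\subseteq U$ be closed over $T$. Put $D=\dim U-\dim X$, and suppose that $\kappa:=\MI(X;U|T)\prec\log p$. Then
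\begin{equation}\label{f:prop}
\En(X|U,T)+\En(U|X,T)\preceq D\kappa\,.
\end{equation}
Equivalently, $\En(X|T)+\En(U|T)\preceq(D+2)\kappa$.
\end{proposition}

\begin{proof}
We use induction on $D$. All entropies, spans, cores and copies are taken over $T$ in addition to the displayed variables. Put $x=\En(X|U)$, $y=\En(U|X)$ and $w=\dim X$.

The case $D=0$ is trivial. Let $D=1$. Some function of $U$ equals $X$ with probability at least $2^{-x}$, so the relation $U=\Span(X|U)$ forces $x\succ0$. Dually, $y\succ0$, and Lemma \ref{l:plane} applies.

Now let $D\ge2$ and suppose that $x+y\succ D\kappa$. By duality we may assume that
\begin{equation}\label{f:y_large}
y\succ D\kappa/2\,.
\end{equation}
Put $X_1=X$. Having $X_1,\dots,X_j$, let $X_{j+1}$ be a copy of $X_j$ over $(U,X_1,\dots,X_{j-1})$. The variables $X_l$ are independent over $U$, and each pair $X_l\subset U$ is closed, with the same parameters $x,y,\kappa$ up to $\approx$. Put
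\[
S_j=\core(U|X_1,\dots,X_j)\,.
\]
Then $S_1=X_1$ and $S_{j+1}\supseteq S_j+X_{j+1}$. If $S_j\ne U$, then $X_{j+1}\not\subseteq S_j$ by Lemma \ref{l:generic}.

We record two facts. First, let $\Theta$ be a function of the variables $X_l$ with $l\ne i$. Then \eqref{f:indep} gives $\MI(X_i;U|\Theta)\preceq\kappa$. In particular,
\begin{equation}\label{f:y_chain}
y\preceq(j-1)\kappa+\En(U|X_1,\dots,X_j)\,.
\end{equation}
Second, suppose in addition that $Z\supsetneq X_i$ is a function of $(X_i,\Theta)$ and that $Z=\core(U|\Xi)$ for some variable $\Xi$ which determines $\Theta$. Then $Z=\core(U|Z,\Theta)$, and $U=\Span(Z|U,\Theta)$ by Lemma \ref{l:generic}. So $Z\subseteq U$ is closed over $\Theta$, and $\MI(Z;U|\Theta)\preceq\kappa$. The induction hypothesis gives
\begin{equation}\label{f:IH}
\En(Z|U,\Theta)+\En(U|Z,\Theta)\preceq(\dim U-\dim Z)\kappa\,.
\end{equation}

Take the first $j$ for which $\dim S_j\ge\dim U-1$ or $\dim S_{j+1}=\dim S_j+1$. There are three cases.

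\medskip

{\bf Case 1:} $S_j=U$. Each earlier step increased the dimension by at least two, so $2(j-1)\le D$. Since $X_1,\dots,X_j$ determine $U$, inequality \eqref{f:y_chain} contradicts \eqref{f:y_large}.

\medskip

{\bf Case 2:} $\dim S_j=\dim U-1$. Put $S=S_j$ and $\sigma=\kappa-\En(U|X_1,\dots,X_j)$. By \eqref{f:y_chain},
\begin{equation}\label{f:case2_y}
y\preceq j\kappa-\sigma\,.
\end{equation}
For each $i\le j$ apply \eqref{f:IH} with $Z=S$ and $\Theta=(X_l)_{l\le j,\,l\ne i}$. Together with \eqref{f:indep} this gives
\begin{equation}\label{f:case2_I}
\MI(X_i;S|U)\preceq\En(S|U,\Theta)\preceq\kappa-\En(U|S,\Theta)\le\sigma\,.
\end{equation}
In particular, $0\preceq\sigma\le\kappa$. We bound $x$ by applying the induction hypothesis inside $U$.

Replace $S$ by $\sum_{l\le j}\Span(X_l|S,U)$ as long as this decreases the dimension. The new $S$ is a function of the old one and of $U$. It is a proper subspace of $U$, it contains $X_1,\dots,X_j$, and we still have $\MI(X_l;S|U)\preceq\sigma$ for all $l\le j$. Thus \eqref{f:trivial_1} holds for $S$ over $U$ with $\lambda=\sigma$.

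Choose $i$ for which $\sigma'=\MI(X_i;S|U)$ is minimal. Let $W\subseteq V$ be a closure of $X_i\subseteq S$ over $U$, and put $Y=V+X_1+\dots+X_j$. Then $W\subseteq V\subseteq Y\subseteq S$, and we write
\[
g=\dim V-\dim W\,,\qquad c=\dim Y-\dim V\,,\qquad h=\dim S-\dim Y\,.
\]
Since $g<D$ and $\sigma'\preceq\kappa$, the induction hypothesis gives
\begin{equation}\label{f:case2_IH}
\En(W|U)+\En(V|U)\preceq(g+2)\sigma'\,.
\end{equation}
After conditioning, $Y=V+\sum_{l\in J}X_l$ for a fixed set $J$ with $|J|\le c$. Using the independence of the $X_l$ over $U$ and then \eqref{f:trivial_1}, we get
\begin{equation}\label{f:case2_low}
(j-c)\sigma'\preceq\sum_{l\le j,\ l\notin J}\MI(X_l;S|U)\preceq\En(S|(X_l)_{l\in J},U)\le\En(V|U)+\En(S|Y,U)\preceq\En(V|U)+h\sigma\,.
\end{equation}
The subspace $W$ is a function of $(X_i,U)$. By Lemma \ref{l:generic}, when we add the $X_l$, $l\ne i$, to $W$ one at a time, the dimension grows at every step. Hence $g+c\ge j-1$. Combining \eqref{f:case2_IH} with \eqref{f:case2_low} and using $\sigma'\preceq\sigma\le\kappa$, we obtain
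\[
\En(W|U)\preceq(g+c+2-j)\sigma'+h\sigma\preceq(g+c+h+1-j)\kappa+\sigma\,.
\]
Finally, $\En(X_i|W)\preceq(\dim W-w)\kappa$ by \eqref{f:trivial_2}, and $\dim S-w\le D-1$. Therefore
\[
x\preceq\En(W|U)+\En(X_i|W)\preceq(D-j)\kappa+\sigma\,.
\]
Adding \eqref{f:case2_y}, we arrive at $x+y\preceq D\kappa$, a contradiction.

\medskip

{\bf Case 3:} $\dim S_{j+1}=\dim S_j+1<\dim U$. Put $B=(U,X_1,\dots,X_{j-1})$, $G=S_{j+1}$ and $R_0=S_j$. The subspace $R_0$ is a function of $(X_1,\dots,X_j)$. Let $R_1$ be the value of the same function at $(X_1,\dots,X_{j-1},X_{j+1})$. By the construction of $X_{j+1}$ we have $X_{j+1}\subseteq R_1\subseteq U$ and $\dim R_1=\dim R_0$, and by the definition of the core $R_1\subseteq G$. Lemma \ref{l:generic} shows that $X_{j+1}\not\subseteq R_0$ and $X_j\not\subseteq R_1$. Hence
\[
G=R_0+X_{j+1}=R_1+X_j=R_0+R_1\,.
\]
The subspaces $R_0,R_1$ are independent over $B$, and both have span $U$ over $B$. Inequality \eqref{f:IH} with $i=j$, $Z=G$ and $\Theta=(X_1,\dots,X_{j-1},R_1)$ gives $\En(G|R_1,B)\preceq(\dim U-\dim G)\kappa$. So Lemma \ref{l:Beck} applies. The rest of the argument is symmetric in $(X_j,R_0)$ and $(X_{j+1},R_1)$, and we may assume that
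\[
\En(R_1|G,R_0,B)\approx0\,.
\]

Now put $Z=\core(U|X_j,X_{j+1})$, so that $X_j+X_{j+1}\subseteq Z\subseteq G$. Then $G=R_0+Z$. Thus $(Z,X_j,B)$ determines $(G,R_0)$, and $\En(R_1|Z,X_j,B)\approx0$. The subspace $Z\cap R_1$ contains $X_{j+1}$ but not $X_j$, so it is a proper subspace of $Z$. By independence over $U$ and by \eqref{f:trivial_2},
\begin{equation}\label{f:case3}
\En(X_{j+1}|Z,X_j,U)\approx\En(X_{j+1}|Z,X_j,B)\preceq\En(X_{j+1}|Z\cap R_1)\preceq(\dim Z-w-1)\kappa\,.
\end{equation}
On the other hand,
\[
x\approx\En(X_{j+1}|X_j,U)=\En(Z|X_j,U)+\En(X_{j+1}|Z,X_j,U)\,,\qquad y\approx\En(U|X_j)\preceq\kappa+\En(U|Z,X_j)\,.
\]
We add these relations, and use \eqref{f:case3} and \eqref{f:IH} with $i=j+1$, $\Theta=X_j$. The result is
\[
x+y\preceq(\dim U-\dim Z)\kappa+(\dim Z-w-1)\kappa+\kappa=D\kappa\,.
\]
This last contradiction proves the proposition.
\end{proof}

Let us return to finite sets. For a flat $Y$ let $\mu(Y)$ be the proportion of the points of $\P$ lying in $Y$, and let $\nu(Y)$ be the proportion of the hyperplanes of $\Pi$ containing $Y$.

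\begin{theorem}\label{t:structure}
There is $C=C(d)$ with the following property. Let $L=\log(4NM)$ and $\I(\P,\Pi)=\rho NM>0$, where $\rho\ge L^C/p$. Then there are flats $\emptyset\ne W\subseteq U\ne\PP^d(\F)$ such that, with $D=\dim U-\dim W$,
\begin{equation}\label{f:structure}
\mu(W)\,\nu(U)\ge L^{-C}\rho^{D+2}
\end{equation}
and
\begin{equation}\label{f:structure_2}
\min\{\mu(W),\nu(U)\}\ge L^{-C}\rho^{D+1}\,,\qquad\min\{\mu(U),\nu(W)\}\ge L^{-C}\rho\,.
\end{equation}
\end{theorem}

\begin{proof}
Otherwise take a counterexample for each $C=1,2,\dots$ Along this sequence $\lambda:=\log(1/\rho)\prec\log p$. Let $(X,V)$ be a uniformly random incidence. After flattening, put $\alpha=\log N-\En(X)\ge0$ and $\beta=\log M-\En(V)\ge0$. Since $\En(X,V)\approx\log(\rho NM)$, we have
\[
\kappa:=\MI(X;V)\approx\lambda-\alpha-\beta\,.
\]
Let $W\subseteq U$ be a closure of $X\subseteq V$. After conditioning, each of $\mu(W)$, $\mu(U)$, $\nu(W)$, $\nu(U)$ is constant up to a factor of two. For $Y=W$ and for $Y=U$ we have $\En(X|Y)\preceq\log(N\mu(Y))$, that is, $-\log\mu(Y)\preceq\alpha+\MI(X;Y)$. Arguing in the same way for $\nu$, we get
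\[
-\log\mu(W)\preceq\alpha+\En(W)\,,\qquad-\log\nu(U)\preceq\beta+\En(U)\,,
\]
\[
-\log\mu(U)\preceq\alpha+\kappa\,,\qquad-\log\nu(W)\preceq\beta+\kappa\,.
\]
Proposition \ref{p:main} gives $\En(W)+\En(U)\preceq(D+2)\kappa$. Lemma \ref{l:trivial} gives $\En(W|U),\En(U|W)\preceq D\kappa$, and hence $\En(W),\En(U)\preceq(D+1)\kappa$. Thus any value of $(W,U)$ satisfies \eqref{f:structure} and \eqref{f:structure_2} with $C=O(1)$, a contradiction.
\end{proof}

For example, let $d=3$ and $N\le M$. If $W=U$ is a line, then $\rho\lesssim P_1/N$. In all other cases \eqref{f:structure} or \eqref{f:structure_2} gives $\rho\lesssim N^{-1/2}$. Hence $\I(\P,\Pi)\lesssim NM/p+M\sqrt N+P_1M$, which is the bound of \cite{Rudnev} up to logarithms.

\begin{proof}[Proof of Theorem \ref{t:main}]
For the upper bound we may assume that $\rho>0$ and $\rho\ge L^C/p$. Let $a\le b$ be the projective dimensions of the flats from Theorem \ref{t:structure}. If $a<b$, then \eqref{f:structure} gives $\rho^{b-a+2}\lesssim P_aQ_b/(NM)$. If $a=b$, then \eqref{f:structure_2} gives $\rho\lesssim\min\{P_a/N,Q_a/M\}$. In both cases $\I(\P,\Pi)\lesssim\mathcal E$.

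Let $\F=\F_p$. The term with $a=0$, $b=d-1$ shows that $\mathcal E\ge(NM)^{d/(d+1)}$. If $NM\le p^{d+1}$, then $NM/p\le\mathcal E$ and we are done. Let $NM>p^{d+1}$. A hyperplane contains a proportion $1/p+O(p^{-d-1})$ of all points, and $NM\ll p^{2d}$. So \eqref{f:variance} and the Cauchy--Schwarz inequality give
\[
|\I(\P,\Pi)-NM/p|\ll p^{(d-1)/2}\sqrt{NM}+NMp^{-d-1}\ll(NM)^{d/(d+1)}\,.\qedhere
\]
\end{proof}

For Theorem \ref{t:tuples} we first count the tuples which span a rich flat. Such a flat may be degenerate.

\begin{lemma}\label{l:heavy}
Let $k>d$, and let $\mu$ be the uniform probability measure on a multiset of $N$ points of $\PP^d(\F)$. Suppose that $\mu(V)\le\delta^{\,\codim V}$ for all flats $V$, where $\delta\le1$, and put $L=\log(4N)$. Let $V$ be the flat spanned by $k$ independent points with law $\mu$. Then for some $C=C(k)$
\[
\Pr\big(V\ne\PP^d(\F),\ \mu(V)\ge L^C/p\big)\le L^C\delta^{k-1}\,.
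\]
\end{lemma}

\begin{proof}
Again take a sequence of counterexamples with $C\to\infty$. Let $\pi$ be the probability in question and put $\eta=\log(1/\delta)$. We regard the elements of the multiset as distinct, and we let $(\xi_1,\dots,\xi_k)$ be uniform on the $\pi N^k$ tuples being counted. After conditioning, $2^{-\lambda-1}<\mu(V)\le2^{-\lambda}$ for a number $\lambda\ge0$ with $\eta\preceq\lambda\prec\log p$.

Let $\xi_0$ be a uniformly random element of the multiset lying in $V$. The pair $(\xi_0,V)$ is flat and $\En(\xi_0|V)\approx\log N-\lambda$. So, with $\alpha=\log N-\En(\xi_0)\ge0$, we have $\MI(\xi_0;V)\approx\lambda-\alpha$. Let $W\subseteq U$ be a closure of the pair formed by the point $\xi_0$ and $V$, and put $w=\dim W\ge1$, $u=\dim U$. By our hypothesis $\En(\xi_0|W)\le\log N-(m-w)\eta$, whence $\En(W)\succeq(m-w)\eta-\alpha$. Proposition \ref{p:main} and the inequality $\eta\preceq\lambda$ now give
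\[
\En(U)\preceq(u-w+2)(\lambda-\alpha)-(m-w)\eta+\alpha\preceq(u+1)\lambda-(m-1)\eta\,.
\]
After conditioning, $V$ is spanned by $U$ and the points $\xi_i$, $i\in J$, for a fixed set $J\subseteq\{1,\dots,k\}$ with $|J|\le m-1-u$. Once $V$ is known, each of the other points has at most $2^{-\lambda}N$ values. Hence
\[
\log(\pi N^k)\approx\En(\xi_1,\dots,\xi_k)\le\En(U)+k\log N-(k-m+1+u)\lambda\,.
\]
It follows that $\log\pi\preceq-(m-1)\eta-(k-m)\lambda\preceq-(k-1)\eta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tuples}]
We may assume that $\delta\le1/2$. Let $\mu_i$ be the law of $\xi_i$, and regard $\Lambda=\Lambda(\mu_1,\dots,\mu_k)$ as a multilinear form.

First we reduce the supports. Replace each $\mu_i$ by the empirical measure of $N=\lceil\delta^{-C_0}\rceil$ independent samples, where $C_0=C_0(k)$ is large. The expectation of the new value of $\Lambda$ equals the old value. The samples lying in a given flat span a subflat generated by at most $m$ of them. By Hoeffding's inequality and the union bound over these generators, with probability at least $1-\delta^k$ no flat gains more than $\delta^d$ in measure. So it is enough to treat uniform measures $\mu_i$ on multisets of size $N$ which satisfy \eqref{f:Frostman} with $2\delta$ in place of $\delta$.

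Let $\mu$ be the average of the $\mu_i$, so that $\Lambda\ll\Lambda(\mu,\dots,\mu)$. Let $\tau=L^C/p$ be the threshold of Lemma \ref{l:heavy} for $\mu$. If $k$ points lie in a hyperplane, then one of them lies in the span $V$ of the others. The probability that this happens with $\mu(V)<\tau$ is at most $k\tau$. The remaining tuples are covered by Lemma \ref{l:heavy}, and therefore $\Lambda\lesssim1/p+\delta^{k-1}$.

Now let $\F=\F_p$. If $p>\delta^{-k}$, then \eqref{f:tuples} follows from the bound just proved, so let $p\le\delta^{-k}$. Averaging the original condition \eqref{f:Frostman} over all hyperplanes, we see that $1/p\le2\delta$. Hence the uniform measure $\omega$ on $\PP^d(\F_p)$ satisfies \eqref{f:Frostman} with $2\delta$ as well. Redefine $\mu$ as the average of $\mu_1,\dots,\mu_k,\omega$. It is uniform on a multiset of size $\delta^{-O(1)}$, and we let $\tau\lesssim1/p$ be its threshold in Lemma \ref{l:heavy}.

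The probability that $k$ uniformly random vectors fail to span $\F_p^m$ and that one of them is zero is $O(p^{-k})$. It follows that
\begin{equation}\label{f:uniform}
\Lambda(\omega,\dots,\omega)=\theta_{k,d}+O(p^{-k})\,.
\end{equation}
Put $f_i=\mu_i-\omega$. The projective group is transitive on points, so $\Lambda(\omega,\dots,f_i,\dots,\omega)=0$. Replacing the measures one at a time, and doing this twice, we get
\[
\Lambda(\mu_1,\dots,\mu_k)-\Lambda(\omega,\dots,\omega)=\sum_{i<j}\Lambda(\mu_1,\dots,\mu_{i-1},f_i,\omega,\dots,\omega,f_j,\omega,\dots,\omega)\,.
\]
Fix $i<j$ and write $f=f_i$, $g=f_j$. Then $|f|,|g|\ll\mu$. The corresponding term is $O(\mathbb E|\Phi(Z)|)$, where $Z$ is the span of $k-2$ independent points with law $\mu$ and
\[
\Phi(Z)=\sum_{q,q'\,:\,Z+q+q'\ne\F_p^m}f(q)g(q')\,.
\]
Let $\Psi(Z)$ be the $(\mu\times\mu)$--measure of the pairs $(q,q')$ for which $Z+q+q'$ is a proper subspace of $\mu$--measure at least $\tau$. We claim that
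\begin{equation}\label{f:Phi}
|\Phi(Z)|\ll\Psi(Z)+\sum_{V\supseteq Z,\ \mu(V)<2\tau}\big(f(V)^2+g(V)^2\big)\,,
\end{equation}
where $V$ runs over hyperplanes. If $\mu(Z)\ge\tau$, then $|\Phi(Z)|\ll\Psi(Z)$. So let $\mu(Z)<\tau$. If $\codim Z=0$ or $\codim Z\ge3$, then $\Phi(Z)=0$. If $\codim Z=1$, then $\Phi(Z)=f(Z)g(Z)$. Finally, if $\codim Z=2$, then $Z$ lies in $p+1$ hyperplanes, and
\[
\Phi(Z)=\sum_{V\supset Z}f(V)g(V)-p\,f(Z)g(Z)\,,\qquad\sum_{V\supset Z}f(V)=p\,f(Z)\,,\qquad\sum_{V\supset Z}g(V)=p\,g(Z)\,.
\]
By the Cauchy--Schwarz inequality, $|\Phi(Z)|\ll\sum_{V\supset Z}(f(V)^2+g(V)^2)$. If $\mu(V)\ge2\tau$, then $f(V)^2+g(V)^2\ll\mu(V\setminus Z)^2$, and the sum of $\mu(V\setminus Z)^2$ over such $V$ is at most $\Psi(Z)$. This proves \eqref{f:Phi}.

Lemma \ref{l:heavy} gives $\mathbb E\,\Psi(Z)\lesssim\delta^{k-1}$. By \eqref{f:variance}, the expectation of the sum in \eqref{f:Phi} is at most
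\[
(2\tau)^{k-2}p^{d-1}\big(\|f\|_2^2+\|g\|_2^2\big)\lesssim p^{d+1-k}\delta^{d}\ll\delta^{k-1}\,.
\]
Together with \eqref{f:uniform} this gives \eqref{f:tuples}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:product}]
An affine subspace of dimension $a$ projects injectively onto some $a$ coordinates, so it contains at most $|A|^a$ points of a Cartesian power of $A$. Thus a random point of $A^d$ satisfies \eqref{f:Frostman} with $\delta=1/|A|$, and \eqref{f:product} follows.

For \eqref{f:singular} replace each zero row by a fixed non--zero vector. This affects at most $m|A|^{m^2-m}$ matrices and does not increase the probability that a row lies in any given linear subspace. The rows then define points of $\PP^{m-1}(\F_p)$ satisfying \eqref{f:Frostman} with $\delta=1/|A|$, and we apply Theorem \ref{t:tuples} with $k=m$.
\end{proof}

{\bf Remark.} Let us prove the lower bound stated in the introduction; compare with \cite{Kovacevic}, where the extremality of the uniform measure is studied. Let $k=d+1$, let $\mu$ be uniform on $A^d$, and put $f=\mu-\omega$. Consider the polynomial
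\[
\varphi(t)=1-\Lambda(\omega+tf,\dots,\omega+tf)\,.
\]
The generating polynomial of the bases of a matroid is log--concave on the positive orthant \cite{AOV}, so $\varphi$ is log--concave on $[0,1)$. As $\varphi'(0)=0$, it does not increase on $[0,1]$. Two given distinct points and $k-2$ uniform points span the space with a probability $\gamma\gg1$ which does not depend on the given points. Hence $\varphi''(0)=-k(k-1)\gamma\|f\|_2^2$. All norms on the polynomials of degree at most $k$ are equivalent, and therefore
\[
\varphi(0)-\varphi(1)=\max_{0\le t\le1}|\varphi(t)-\varphi(0)|\gg\|f\|_2^2\ge|A|^{-d}-p^{-d}\,.
\]
By \eqref{f:uniform}, for $|A|\le c(d)p$ we get $\Cf_{d+1}(A^d)-\theta_{d+1,d}|A|^{d(d+1)}\gg|A|^{d^2}$.

\section{Some applications}\label{sec:applications}

We start with non--degenerate hyperplanes. Suppose that such a hyperplane has at least $\rho N$ points of $\P$ and contains a given $b$--dimensional flat. Then it can be obtained from this flat by adjoining $d-1-b$ points of $\P$ in at least $(\rho N/100)^{d-1-b}$ ways. The dual statement holds for non--degenerate points lying on at least $\rho M$ hyperplanes of $\Pi$. Thus the families of these hyperplanes and of these points satisfy, respectively,
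\begin{equation}\label{f:PQ}
Q_b\ll\rho^{-(d-1-b)}\qquad\mbox{and}\qquad P_a\ll\rho^{-a}\,.
\end{equation}

\begin{proof}[Proof of Corollary \ref{c:nondeg}]
Let $4\rho NM>0$ be the number of incidences in question. Keep only the non--degenerate hyperplanes with at least $\rho N$ points and the non--degenerate points on at least $\rho M$ hyperplanes. At least $2\rho NM$ incidences remain. We apply Theorem \ref{t:main} to this configuration, bounding each minimum in \eqref{f:main} by the geometric mean. Either $\rho\lesssim1/p$, or for some $a\le b$ we have, by \eqref{f:PQ},
\[
\rho^{b-a+2}NM\lesssim P_aQ_b\ll\rho^{-(d-1-b+a)}\,.
\]
In the second case $\rho^{d+1}NM\lesssim1$, as required.

For sharpness let $n$ be large, $dn^2<p$, and write $[n]=\{1,\dots,n\}$. Take $\P=[n]^{d-1}\times[dn^2]$ and the hyperplanes $x_d=a_1x_1+\dots+a_{d-1}x_{d-1}+b$ with $a_i\in[n]$, $b\in[n^2]$. Then $N=dM=dn^{d+1}$, and there are $n^{2d}$ incidences. Every hyperplane is non--degenerate. The points lying on at least $n^{d-1}/(2d)$ hyperplanes carry at least half of the incidences. They are non--degenerate, because at most $n^{d-2}$ of the hyperplanes through a point contain a given line.
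\end{proof}

Elekes and T\'oth \cite{ET} proved that $N$ points of $\R^d$ have $O(N^d/r^{d+1}+N^{d-1}/r^{d-1})$ sufficiently non--degenerate hyperplanes with at least $r$ points. We obtain a refined form of this bound, up to logarithms, over every field.

\begin{corollary}\label{c:ET}
Let $\P\subseteq\PP^d(\F)$, $|\P|=N$, and $r\ge\max\{1,\,p^{-1}N\log^{C}(4N)\}$, where $C=C(d)$ is large. The number of non--degenerate hyperplanes containing at least $r$ points of $\P$ is, up to a power of $\log(4N)$, at most
\[
\sum_{a=0}^{d-1}\min\{P_a,r\}\,\frac{N^{d-a}}{r^{d+1-a}}\,.
\]
For $\P=A^d$ this number is $\lesssim|A|^{d^2}/r^{d+1}$.
\end{corollary}

\begin{proof}
By dyadic summation it is enough to count the hyperplanes having between $r$ and $2r$ points. Let $M$ be their number; then $M\le N^d$. Theorem \ref{t:structure} gives flats $W\subseteq U$ of projective dimensions $a\le b$. Since $\nu(U)>0$, the flat $W$ lies in one of our hyperplanes, and so $N\mu(W)\le\min\{P_a,2r\}$. By \eqref{f:structure} and \eqref{f:PQ},
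\[
(r/N)^{b-a+2}\lesssim\frac{\min\{P_a,r\}}{N}\cdot\frac{(N/r)^{d-1-b}}{M}\,,
\]
which is the first bound. For $\P=A^d$ we have $P_a\le|A|^a$ and we may assume that $r\le|A|^{d-1}$. Then the term with $a=0$ dominates.
\end{proof}

Our next application concerns complete bipartite subgraphs in an incidence graph with $\rho NM$ edges. When $N$ and $M$ are large in terms of $\rho$, there is always such a subgraph with $\gg\rho^{d-1}NM$ edges. This was proved in \cite{AS} for $\R$ and in \cite{MST} for all fields, and \cite{MST} shows that it is sharp for suitable finite fields. The lattice construction of \cite{AS} has no such subgraph with more than $O(\rho^{(d+1)/2}NM)$ edges; see \cite{Do} for matching lower bounds in $\R^4$ and $\R^5$ in certain ranges. We show that the exponent of the lattice construction holds in positive characteristic too, once $\rho$ is slightly larger than $1/p$.

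\begin{corollary}\label{c:AS}
Let $d\ge3$ and $\I(\P,\Pi)=\rho NM$, where
\[
\rho\ge\max\big\{p^{-1},\,N^{-1/(d-1)},\,M^{-1/(d-1)}\big\}\cdot\log^{C}(4NM)
\]
and $C=C(d)$ is large. Then the incidence graph contains a complete bipartite subgraph with $\gtrsim\rho^{(d+1)/2}NM$ edges.
\end{corollary}

\begin{proof}
Take $W\subseteq U$ from Theorem \ref{t:structure}. Suppose that $W$ is a point. Then $1/N\gtrsim\rho^{D+1}$ by \eqref{f:structure_2}, and our assumption forces $D=d-1$. So $U$ is a hyperplane, and \eqref{f:structure} gives $1/(NM)\gtrsim\rho^{d+1}\ge\rho^{2(d-1)}$, contrary to the assumption. Thus $W$ is not a point and, dually, $U$ is not a hyperplane. Hence $D\le d-3$ and
\[
\mu(W)\nu(W)\cdot\mu(U)\nu(U)\gtrsim\rho^{D+4}\ge\rho^{d+1}\,.
\]
For one of the two flats, the points on it and the hyperplanes through it form the required subgraph.
\end{proof}

Finally, we consider the whole distribution of the determinant.

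\begin{corollary}\label{c:det}
Let $m\ge2$, $A\subseteq\F_p$, $|A|\ge2$, and let $\Delta$ be the determinant of a uniformly random $m\times m$ matrix with entries in $A$. Then
\[
\sum_{t\in\F_p}\Big|\Pr(\Delta=t)-\frac1p\Big|\ll_m\frac1{\sqrt p}+\Big(\frac p{|A|^{m-1}}\Big)^{1/2}\log^{O_m(1)}|A|\,.
\]
\end{corollary}

\begin{proof}
Write $\Delta=v\cdot\xi$, where $\xi$ is the last row and $v$ is the vector of its cofactors, and let $\xi'$ be one more independent row. By convexity,
\[
\sum_t\Big(\Pr(\Delta=t)-\frac1p\Big)^2\le\mathbb E\sum_t\Big(\Pr(v\cdot\xi=t\,|\,v)-\frac1p\Big)^2=\Pr\big(v\cdot(\xi-\xi')=0\big)-\frac1p\,.
\]
The last probability is the probability that the matrix with last row $\xi-\xi'$ is singular. This row lies in a subspace of codimension $c$ with probability at most $|A|^{-c}$. As in the proof of \eqref{f:singular}, the right--hand side is therefore $O(p^{-2}+|A|^{1-m}\log^{O(1)}|A|)$. It remains to use the Cauchy--Schwarz inequality.
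\end{proof}

Thus $\Delta$ is equidistributed in $\F_p$, with a power saving, for all sets with $|A|\ge p^{1/(m-1)+\varepsilon}$. Intervals show that this can fail for $|A|\le p^{1/m-\varepsilon}$.

\end{document}
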